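\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amssymb,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\Capa}{\mathrm{Cap}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathsf d}

\begin{document}

\title[Disconnection beyond leading order]{Disconnection beyond leading order for interlacements and the free field on the cable system}
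\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gaussian free field on the cable system of $\bbZ^d$, $3\le d\le5$, conditioned on the event that the blow-up by a factor $N$ of a convex body is disconnected from infinity in a supercritical level set. Equivalently, we condition the joint occupation-time field of random interlacements and a critical loop soup. We show that the cost of disconnection has, after the capacity term, a second term of exact order $N^{(d-1)(d-2)/d}$, and that the separating interface is pushed to a distance of order $N^{2/d}$ from the body. We then identify the conditioned field in total variation on macroscopic sets away from the boundary of the body. Inside, it is a free field with zero boundary condition, seen at its critical level. Outside, for all but a vanishing set of levels, it is an independent such field plus a deterministic function. The tilted measure that gives the correct leading order is asymptotically singular to the conditioned law. For the vacant set of random interlacements we prove a weaker result in the same direction: on average over the level, conditioning on disconnection makes the number of trajectories sub-Poissonian.
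\end{abstract}

\maketitle

\section{Introduction}

The vacant set of random interlacements and the level sets of the Gaussian free field have a common way of isolating a macroscopic body in their supercritical phase. The local intensity moves to its critical value on the body and relaxes harmonically outside. The resulting cost, a multiple of the capacity, was computed in \cite{LS,Sz17,NS} for interlacements and in \cite{Sz15,Ni} for the free field; see \cite{CMN} for other Gaussian fields. Chiarini and Nitzschner \cite{CN2} showed that, given disconnection, local averages of the occupation times follow the profile of the \emph{tilted interlacements} of \cite{LS}, and they proved the analogue for the free field in \cite{CN1}. These results required the equality of certain critical levels, which has since been proved in \cite{DGRS,DGRST}.

All these statements have the precision of large deviations. They leave three questions open. How large is the correction to the capacity term? Where does the separating surface lie? Does the tilted measure approximate the conditioned law, or does it only have the same averages? We answer these questions on the cable system, in the dimensions below the upper critical one. To our knowledge these are the first results on disconnection of a macroscopic body that go beyond leading order in a model of this type.

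\medskip

Here is the setting. Let $3\le d\le5$, let $\bbG$ be the cable system of $\bbZ^d$, obtained by replacing edges with segments, and let $\varphi$ be the Gaussian free field on $\bbG$. For $u>0$ we put
\[
\psi=\varphi+\sqrt{2u}.
\]
By the isomorphism theorems of \cite{Sz12,Lu}, $\psi^2/2$ has the law of the total occupation time of random interlacements at level $u$ and an independent loop soup of intensity $1/2$. The set $\{\psi>0\}$ percolates for every $u>0$, and $u=0$ is critical \cite{Lu}.

Fix a compact convex set $A\subseteq\bbR^d$ with non-empty interior, and let $A_N=(NA)\cap\bbZ^d$. The \emph{disconnection event} is
\begin{equation}
\cD^u_N=\{\text{no unbounded component of $\{\psi>0\}$ meets $A_N$}\}.
\end{equation}
Let $\cC^u$ be the closure of the union of $A_N$ and the components of $\{\psi\ne0\}$ that meet $A_N$. This set is bounded exactly on $\cD^u_N$, and its outer boundary is the \emph{interface}. Two numbers govern the problem:
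\begin{equation}\label{eq:scales}
w=(N^2/u)^{1/d},\qquad n=(N/w)^{d-1}=uwN^{d-3}=(uN^{d-2})^{\frac{d-1}{d}}.
\end{equation}

Our first result, Theorem~\ref{thm:cost}, states that
\begin{equation}\label{eq:introcost}
-\log\bbP[\cD^u_N]-\frac ud\,\Capa(A)N^{d-2}\asymp(uN^{d-2})^{\frac{d-1}{d}},
\end{equation}
where $\Capa$ is the Brownian capacity. This holds uniformly in $u$ down to the critical window $u\asymp N^{2-d}$.

Theorem~\ref{thm:interface} shows that the interface is repelled to distance $w$. Given $\cD^u_N$, the capacity of $\cC^u$ is that of a neighborhood of $NA$ of thickness comparable to $w$. Moreover, most of the harmonic measure of $\cC^u$ lies within distance $O(w)$ of $NA$. For $d=3$ and fixed $u$, with conditional probability tending to one,
\begin{equation}
cN^{2/3}\le\max_{x\in\cC^u}\mathrm{dist}(x,NA)\le C(N\log N)^{2/3}.
\end{equation}

Theorem~\ref{thm:field} identifies the conditioned field. Let $\varphi^\circ$ be the free field with zero boundary condition on the boundary of $A_N$. On the blow-up of any compact set disjoint from $\partial A$,
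\begin{equation}\label{eq:introfield}
\text{the law of $\psi$ given $\cD^u_N$ is within $N^{-c}$ in total variation of the law of $\varphi^\circ+m$.}
\end{equation}
Here $m$ is deterministic and vanishes inside the body. For sets inside the body, \eqref{eq:introfield} holds for every $u$. For general sets it holds for $u$ in a given compact interval outside a set of measure at most $N^{-c}$.

Thus conditioning makes the interior exactly critical, and it screens the inside from the outside. By contrast, the tilted measure is the law of $\varphi+\sqrt{2u}(1-h_{A_N})$, with $h_{A_N}$ the equilibrium potential of $A_N$. It has the wrong covariance. Outside the body its mean is also wrong, by an amount of order $N^{-(d-2)/d}$. This is much larger than the fluctuations $N^{-(d-2)/2}$ of macroscopic averages, and the two laws are asymptotically singular for every $u$.

\medskip

The scale $w$ results from a competition. Moving the interface to distance $s$ increases the capacity term by $usN^{d-3}$. Keeping it within distance $s$ means preventing a critical cluster from crossing each of $(N/s)^{d-1}$ boxes. The two costs agree at $s=w$. The exponent $2/d$ equals $\nu/(1+\nu)$, where $\nu=2/(d-2)$ is the correlation length exponent studied in \cite{DPR}. The same relation gives the width of the front in planar gradient percolation \cite{No}.

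We use several known tools. The description of a bounded off-critical cluster as a critical one weighted by its capacity is taken from the work of Drewitz, Pr\'evost and Rodriguez \cite{DPR}; see also \cite{DW}. The only quantitative input on critical clusters is a crossing estimate of Cai and Ding \cite{CD}. The field outside the body is treated with an inequality of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}, together with the familiar fact that a variance is the derivative of a mean and is therefore small on average. The main new steps are a conditional variance argument that produces thick protrusions of the cluster, a local exponential moment bound applied at the extreme point of the interface, and the use of the Markov property from both sides of the interface.

We do not prove the analogues of these theorems for the vacant set, the model of \cite{CN2}. That would seem to require near-critical information which is not available. For the vacant set we obtain only Proposition~\ref{prop:vacant}, which shows that tilted interlacements have the wrong fluctuations there too.

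\medskip

Section~\ref{sec:notation} fixes notation and lists the facts we use. Section~\ref{sec:critical} contains the estimates on the critical cluster of $A_N$. The cost and the interface are treated in Section~\ref{sec:cost}, and the conditioned field in Section~\ref{sec:field}. The Appendix compares discrete and Brownian capacities of convex bodies.

Constants $c,C$ are positive and may change from line to line. They depend on $d$ and $A$, and also on the interval $I$ and the set $F$ in the statements where these appear.

\section{Notation and useful results}\label{sec:notation}

We view $\bbG$ as the union of the unit segments of $\bbR^d$ that join neighboring vertices, and $|\cdot|$ is the Euclidean norm. For a vertex $x$ and an integer $r$, the sets $B(x,r)$, $\mathring B(x,r)$ and $\partial B(x,r)$ consist of the points of $\bbG$ at sup-distance $\le r$, $<r$ and $=r$ from $x$. For a set $T$ of vertices, $\partial T$ is the set of vertices of $T$ with a neighbor outside $T$. We abbreviate
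\[
K=A_N,\qquad \dd(x)=\mathrm{dist}(x,NA),\qquad K_t=\{x\in\bbG:\dd(x)\le t\}.
\]

Each cable has intrinsic length $d$, and $\cE(f)=\frac12\int_\bbG(f')^2$. If $f$ is linear on the cables, then $\cE(f)=\frac1{2d}\sum_{\{x,y\}}(f(x)-f(y))^2$, the sum being over edges. Let $X$ be the associated diffusion, with law $P_x$. We write $H_G$ for the entrance time of a closed set $G$, and $g_V$ for the Green function killed outside an open set $V$. On vertices, $g=g_\bbG$ is the Green function of simple random walk. We put $g_V(\nu,\nu')=\langle\nu,g_V\nu'\rangle$ for measures $\nu,\nu'$. We use the Harnack inequality and the standard bounds \cite{La}
\begin{equation}\label{eq:green}
g(x,y)\le C(1+|x-y|)^{2-d},\qquad g_{\mathring B(z,2r)}(x,y)\ge cr^{2-d}\quad\text{for }x,y\in B(z,r).
\end{equation}

A compact set $G\subseteq\bbG$ has equilibrium potential $h_G(x)=P_x[H_G<\infty]=ge_G(x)$ and capacity $\capa(G)=e_G(G)=\cE(h_G)$. The capacity is the least energy of a function that is at least $1$ on $G$ and vanishes at infinity. For $G_1\subseteq G_2$, the strong Markov property and the symmetry of $g$ give
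\begin{equation}\label{eq:increment}
h_{G_2}-h_{G_1}=g_{G_1^c}e_{G_2},\qquad
\capa(G_2)-\capa(G_1)=\cE(h_{G_2}-h_{G_1})=\langle e_{G_2},1-h_{G_1}\rangle .
\end{equation}

\begin{lemma}\label{lem:escape}
\textup{(i)} Let $G\subseteq\bbG$ be compact and contained in a compact convex set of diameter at most $D$, where $D\ge1$. If $x$ is at distance $t$ from the convex set, then $1-h_G(x)\ge ct/(D+t)$.

\textup{(ii)} Let $C\le t\le T\le N$ and $\dd(x)\le t$. Then $X$ moves to distance $T$ from $x$ before hitting $K$ with $P_x$-probability at most $C(t/T)^c$. The same holds if $K$ is replaced by the set of vertices of a half-space at distance at most $t$ from $x$.
\end{lemma}

\begin{proof}
(i) Let $\ell$ be the signed distance to the supporting hyperplane at the point of the convex set nearest to $x$. Then $\ell(X)$ is a continuous martingale started from $t$. It reaches $C_0(D+t)$ before $0$ with probability $t/(C_0(D+t))$. From there $G$ is hit with probability at most $1/2$ if $C_0$ is large, by \eqref{eq:green} and $\capa(G)\le CD^{d-2}$.

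(ii) By convexity, for $t\le\ell\le N$ there is a Euclidean ball of radius $c\ell$ within distance $2\ell$ of $x$ that is contained in $NA$, or in the half-space. By \eqref{eq:green}, the diffusion hits a vertex of this ball with probability at least $c$ while moving from distance $2\ell$ to distance $C\ell$ from $x$. Iterate over a geometric sequence of values of $\ell$.
\end{proof}

Let $\varphi^V$ be the centered Gaussian field with covariance $g_V$, and $\varphi=\varphi^\bbG$. The following facts are from \cite{Lu}.

The field has the \emph{strong Markov property}. Suppose $G$ is a random compact set such that, for each open $O$, the event $\{G\subseteq O\}$ is determined by the field on $O$. Given $G$ and the field on it, $\varphi^V$ is then the harmonic extension of these values plus a field with the law of $\varphi^{V\setminus G}$. This applies to the closure of the union of the sign components that meet a given finite set.

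The field $\varphi$ can be coupled with a Poisson process of loops on $\bbG$, the \emph{loop soup}, so that the clusters of loops are the components of $\{\varphi\neq0\}$. These components are almost surely bounded. The loops contained in $V$ are coupled in the same way with $\varphi^V$.

Finally, random interlacements at level $u$ on $\bbG$ form a Poisson process of trajectories that avoids a compact set $G$ with probability $e^{-u\,\capa(G)}$.

Decreasing functions of the loop soup are positively correlated, by the FKG inequality for Poisson processes \cite[Theorem 20.4]{LP}. For $3\le d\le5$, \cite[Theorem 1.2]{CD} states that $\{\varphi\ge0\}$ connects $B(0,r)$ to $\partial B(0,R)$ with probability at most $C(r/R)^{d/2-1}$. We can therefore fix an integer $L\ge 2$ such that, for all $r\ge1$ and all vertices $x$,
\begin{equation}\label{eq:cross}
\bbP[E(x,r)]\ge\tfrac12,\quad\text{where } E(x,r)=\{\text{no loop cluster meets both $B(x,r)$ and $\partial B(x,Lr)$}\}.
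\end{equation}
This is the only use of the restriction $d\le5$.

\section{The critical cluster of a convex body}\label{sec:critical}

Let $\cC=\cC^0$ be the closure of the union of $K$ and the loop clusters that meet it, and put
\[
\Delta=\capa(\cC)-\capa(K),\qquad Z=\bbE[e^{-u\Delta}],\qquad d\bbQ=Z^{-1}e^{-u\Delta}\,d\bbP .
\]
We first reduce the conditioning to the weighted measure $\bbQ$. For the cluster of a point this is in \cite{DPR}, and we include the short proof.

\begin{lemma}\label{lem:tilt}
One has $\bbP[\cD^u_N]=e^{-u\,\capa(K)}Z$. The law of $\cC^u$ given $\cD^u_N$ is the law of $\cC$ under $\bbQ$.
\end{lemma}

\begin{proof}
The components of $\{\psi<0\}$ lie in $\{\varphi<0\}$ and are bounded. Hence $\cD^u_N=\{\cC^u\text{ is bounded}\}$ almost surely. Let $B$ be a large box. On $B$ we have $\psi=\varphi+\sqrt{2u}\,h_B$. For measurable $\Phi\ge0$, the Cameron--Martin formula therefore gives
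\[
\bbE[\Phi(\cC^u);\cC^u\subseteq\mathring B]=\bbE\big[\Phi(\cC)\,e^{\sqrt{2u}\langle e_B,\varphi\rangle-u\,\capa(B)};\cC\subseteq\mathring B\big].
\]
The field $\varphi$ vanishes on the boundary of $\cC$. Given $\cC\subseteq\mathring B$, the variable $\langle e_B,\varphi\rangle$ is thus centered Gaussian. By \eqref{eq:increment}, its variance is $g_{\cC^c}(e_B,e_B)=\capa(B)-\capa(\cC)$. The right-hand side equals $\bbE[\Phi(\cC)e^{-u\,\capa(\cC)};\cC\subseteq\mathring B]$. Now let $B\uparrow\bbG$.
\end{proof}

The next lemma shows that $\cC$ sticks out of the body at every scale, with a protrusion of full capacity.

\begin{lemma}\label{lem:protrusion}
There is $\delta>0$ with the following property. Let $s$ be an integer with $C\le s\le N$, let $z\in\partial(NA)$, let $\bar z$ be a nearest vertex, and put $U=\mathring B(\bar z,4s)$. Let $\widehat Q$ be the closure of the cluster of $Q=K\cap U$ formed by the loops contained in $U$. Then the set $\Pi=\{x\in\widehat Q:\dd(x)\ge\delta s\}$ satisfies
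\[
\bbP[\capa(\Pi)\ge cs^{d-2}]\ge c .
\]
\end{lemma}

\begin{proof}
Let $\mathbf n$ be an outer unit normal to $NA$ at $z$. Let $y$ be a vertex nearest to $z+s\mathbf n$, and put $r=\lfloor s/(4\sqrt dL)\rfloor$. Then $\dd\ge s/2$ on $B(y,Lr)$. Let $\nu$ be the uniform probability on the vertices of $B(y,r)$. Let $\nu'$ be the uniform probability on the vertices of a ball of radius $cs$ that lies in $NA$ and within distance $s$ of $z$. By \eqref{eq:green},
\[
\|g\nu\|_\infty+\|g\nu'\|_\infty\le Cs^{2-d},\qquad g_U(\nu,\nu')\ge cs^{2-d}.
\]

Put $Y=\langle\nu,\varphi^U\rangle$. Let $Y_1$ be its conditional expectation given the field on $Q$. Let $Y_2$ be its conditional expectation given $\widehat Q$ and the field on $\widehat Q$. The variable $Y_1$ is centered Gaussian, and projecting onto $\langle\nu',\varphi^U\rangle$ shows that
\[
\bbE[Y_1^2]\ge g_U(\nu,\nu')^2/g_U(\nu',\nu')\ge cs^{2-d}.
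\]
By the strong Markov property, $Y_2=\sum_{x\in\widehat Q}\nu(x)\varphi^U_x$. In particular $Y_2=0$ on $E(y,r)$, an event of probability at least $1/2$. Since $Y_1$ is Gaussian, any such event carries a fixed fraction of $\bbE[Y_1^2]$. Therefore
\begin{equation}\label{eq:deficit}
\bbE[(Y_2-Y_1)^2]\ge\bbE[Y_1^2;E(y,r)]\ge c_1s^{2-d}.
\end{equation}

The left-hand side is the expected difference of the two conditional variances of $Y$. With $v=g_{U\setminus Q}\,\nu$, this difference is
\[
g_{U\setminus Q}(\nu,\nu)-g_{U\setminus\widehat Q}(\nu,\nu)=E_\nu\big[v(X_{H_{\widehat Q}});H_{\widehat Q}<H_{U^c}\big].
\]
We have $v\le Cs^{2-d}$ everywhere. If $\dd(x)<\delta s\le s/4$, the diffusion from $x$ must travel a distance $s/4$ to reach the support of $\nu$. Lemma~\ref{lem:escape}(ii) then gives $v(x)\le c_1s^{2-d}/2$, provided $\delta$ is small and $s$ is large. The difference is thus at most
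\[
\tfrac12c_1s^{2-d}+Cs^{2-d}P_\nu[H_\Pi<\infty].
\]
By \eqref{eq:deficit}, the random variable $P_\nu[H_\Pi<\infty]\in[0,1]$ has expectation at least $c$. It is therefore at least $c$ with probability at least $c$. Finally, $P_\nu[H_\Pi<\infty]=\langle e_\Pi,g\nu\rangle\le Cs^{2-d}\capa(\Pi)$.
\end{proof}

\begin{prop}\label{prop:lowertail}
For integers $s$ with $C\le s\le N/C$,
\[
\bbP[\Delta\le csN^{d-3}]\le\exp\{-c(N/s)^{d-1}\}.
\]
\end{prop}

\begin{proof}
Choose $k\ge c(N/s)^{d-1}$ points $z_i\in\partial(NA)$ at mutual distance at least $100ds$. This is possible because the nearest-point projection onto an inscribed ball of radius $cN$ is $1$-Lipschitz and maps $\partial(NA)$ onto the sphere. The boxes $B_i=B(\bar z_i,8s)$ are disjoint. Hence the sets $\Pi_i\subseteq\cC$ given by Lemma~\ref{lem:protrusion} are independent.

Let $f=h_\cC-h_K$, so that $\Delta=\cE(f)$ by \eqref{eq:increment}. On $\Pi_i$ we have $f=1-h_K\ge cs/N$, by Lemma~\ref{lem:escape}(i). Write $\cE_{B_i}$ for the energy carried by $B_i$. Since $f$ vanishes on at least $cs^d$ vertices of $B_i$, the Poincar\'e inequality gives $\int_{B_i}f^2\le Cs^2\cE_{B_i}(f)$.

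Take a cutoff $\zeta_i$ with slope at most $C/s$ that equals $1$ on $B(\bar z_i,4s)$ and vanishes outside $B_i$. Then
\[
c(s/N)^2\capa(\Pi_i)\le\cE(\zeta_if)\le C\cE_{B_i}(f).
\]
Summing over $i$ gives $\Delta\ge c(s/N)^2\sum_i\capa(\Pi_i)$. By Lemma~\ref{lem:protrusion} and the Chernoff bound, the sum is at least $cks^{d-2}$ outside an event of probability $e^{-ck}$.
\end{proof}

The last lemma of this section is a local estimate under $\bbQ$. It is uniform in $N$ and $u$.

\begin{lemma}\label{lem:local}
Suppose that $B(y,Lr)$ does not meet $K$, and let
\[
\Delta_{y,r}=\capa(\cC)-\capa\big(\cC\setminus\mathring B(y,r)\big).
\]
Then $\bbE_\bbQ[e^{u\Delta_{y,r}}]\le2$.
\end{lemma}

\begin{proof}
The variable $W=\exp\{-u\,\capa(\cC\setminus\mathring B(y,r))\}$ and the event $E(y,r)$ are both decreasing in the loop soup. On $E(y,r)$, the set $\cC$ does not meet $\mathring B(y,r)$. By the FKG inequality and \eqref{eq:cross},
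\[
\bbE[e^{-u\,\capa(\cC)}]\ge\bbE[W;E(y,r)]\ge\tfrac12\bbE[W].
\]
The expectation in the statement is $\bbE[W]/\bbE[e^{-u\,\capa(\cC)}]$.
\end{proof}

\section{Cost of disconnection and position of the interface}\label{sec:cost}

Recall $w$ and $n$ from \eqref{eq:scales}. The condition $C\le w\le N/C$ below means that $uN^{d-2}$ is large and $u/N^2$ is small. It holds for any fixed $u>0$ once $N$ is large.

\begin{theorem}\label{thm:cost}
If $C\le w\le N/C$, then
\[
cn\le-\log\bbP[\cD^u_N]-\frac ud\,\Capa(A)N^{d-2}\le Cn .
\]
\end{theorem}

Let $\rho=\max_{x\in\cC^u}\dd(x)$. Let $\bar e=e_{\cC^u}/\capa(\cC^u)$ be the harmonic measure of the interface seen from infinity.

\begin{theorem}\label{thm:interface}
\textup{(i)} If $C\le w\le N/C$, then given $\cD^u_N$, with probability at least $1-2e^{-n}$,
\[
cwN^{d-3}\le\capa(\cC^u)-\capa(A_N)\le CwN^{d-3},\qquad\rho\ge cw,\qquad\langle\bar e,\dd\wedge N\rangle\le Cw .
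\]

\textup{(ii)} Let $I\subseteq(0,\infty)$ be a compact interval. For large $N$ and all $u\in I$,
\[
\bbP\big[\rho\ge C(N\log N)^{2/3}\,\big|\,\cD^u_N\big]\le N^{-1}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
Let $r=\lfloor w\rfloor$, and cover $\partial K$ by at most $Cn$ boxes $B(x,r)$ centered in $\partial K$. By the FKG inequality and \eqref{eq:cross}, all the events $E(x,r)$ occur with probability at least $2^{-Cn}$. A path from $K$ to the complement of $NA$ passes through $\partial K$. So on this event $\cC\subseteq K_{Cw}$, and Proposition~\ref{prop:capacity} gives $u\Delta\le CuwN^{d-3}=Cn$. Hence $Z\ge e^{-C_1n}$.

In the other direction, Proposition~\ref{prop:lowertail} with $s=r$ gives $Z\le e^{-cuwN^{d-3}}+e^{-cn}$. Since $n$ is large, we obtain
\begin{equation}\label{eq:Z}
e^{-C_1n}\le Z\le e^{-cn}.
\end{equation}
By Proposition~\ref{prop:capacity}, $u\,\capa(K)$ differs from $\frac ud\Capa(A)N^{d-2}$ by at most $CuN^{d-3}=Cn/w$. As $w$ is large, the theorem follows from Lemma~\ref{lem:tilt}.
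\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interface}]
By Lemma~\ref{lem:tilt} we may work with $\cC$ under $\bbQ$.

(i) By \eqref{eq:Z}, $\bbQ[u\Delta\ge(C_1+1)n]\le e^{-n}$, which is the upper bound on $\Delta$. For the lower bound take $s=\lfloor\varepsilon w\rfloor$. Since $\bbQ\le e^{C_1n}\bbP$, Proposition~\ref{prop:lowertail} gives
\[
\bbQ[\Delta\le csN^{d-3}]\le\exp\{C_1n-c\varepsilon^{1-d}n\}\le e^{-n}
\]
if $\varepsilon$ is a small enough constant.

The two other claims follow from these bounds. If $\rho\le N$, Proposition~\ref{prop:capacity} gives $\Delta\le C(\rho+1)N^{d-3}$, and so $\rho\ge cw$. By \eqref{eq:increment} and Lemma~\ref{lem:escape}(i), $\Delta\ge cN^{-1}\langle e_\cC,\dd\wedge N\rangle$. It remains to divide by $\capa(\cC)\ge cN^{d-2}$.

(ii) Suppose that $\rho$ is large and is attained at $x\in\cC$. Let $r$ be the power of two with $\rho/(8\sqrt dL)<r\le\rho/(4\sqrt dL)$. Choose $y\in(r/8)\bbZ^d$ at sup-distance at most $r/8$ from $x$. Then $B(y,Lr)$ does not meet $NA$.

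Put $G=\cC\setminus\mathring B(y,r)$. This set lies in the closed $\rho$-neighborhood of $NA$, a convex set of diameter at most $C(N+r)$ with $x$ on its boundary. Moving outward from $x$ by $r/8$, we find a vertex $x'\in B(y,r/2)$ at distance at least $r/16$ from that convex set. Lemma~\ref{lem:escape}(i) gives $1-h_G(x')\ge cr/(N+r)$. The function $1-h_G$ is non-negative and harmonic in $\mathring B(y,r)$. By the Harnack inequality,
\begin{equation}\label{eq:unscreened}
1-h_G\ge cr/(N+r)\quad\text{on }B(y,r/2).
\end{equation}

Since $x$ is joined to $K$ in $\cC$, the set $\cC\cap B(y,r/2)$ contains a path $\gamma$ of sup-diameter at least $r/4$. This path contains at least $cr$ vertices $x_i$ with $|x_i-x_j|\ge|i-j|$. The uniform probability on them has Green energy at most $C(\log r)/r$, so $\capa(\gamma)\ge cr/\log r$. The function $h_{G\cup\gamma}-h_G$ equals $1-h_G$ on $\gamma$. By \eqref{eq:increment} and \eqref{eq:unscreened},
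\[
\Delta_{y,r}\ge\cE(h_{G\cup\gamma}-h_G)\ge\frac{cr^3}{(N+r)^2\log r}.
\]

For a given $r$ there are at most $C(1+N/r)^d$ possible points $y$. Lemma~\ref{lem:local} and a union bound give, for $t\ge C$,
\[
\bbQ[\rho\ge t]\le\sum_{r=2^j\ge ct}C(1+N/r)^d\exp\Big\{-\frac{cur^3}{(N+r)^2\log r}\Big\}.
\]
For $t=C(N\log N)^{2/3}$ with $C$ large, the sum is at most $N^{-1}$.
\end{proof}

\begin{remark}
In \cite{CN1,CN2} the body is separated from the boundary $S_N$ of the box $[-MN,MN]^d$, where $A\subseteq(-M,M)^d$. The corresponding event for $\{\psi>0\}$ lies between $\{\cC^u\subseteq K_{Cw}\}$ and $\cD^u_N$. The proof of Theorem~\ref{thm:cost} therefore applies to it, with constants depending on $M$. For fixed $u$, its probability given $\cD^u_N$ tends to one by Theorem~\ref{thm:interface}(ii). So the two conditionings are asymptotically the same.
\end{remark}

\section{The conditioned field}\label{sec:field}

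Let $\varphi^\circ=\varphi^{\bbG\setminus\partial A_N}$. Its restrictions to the inside and to the outside of $\partial A_N$ are independent.

\begin{theorem}\label{thm:field}
Let $I\subseteq(0,\infty)$ be a compact interval and $F\subseteq\bbR^d\setminus\partial A$ a compact set. For large $N$ and $u\in I$ there is a deterministic function $m$ on $\bbG\cap NF$, equal to zero in $NA$, such that
\begin{equation}\label{eq:mean}
cN^{-\frac{d-2}{d}}\le\sqrt{2u}\,(1-h_{A_N})-m\le CN^{-\frac{d-2}{d}}\quad\text{outside }NA,
\end{equation}
and such that the following holds. Let $\tau_N(u)$ be the total variation distance between the law of $\psi$ given $\cD^u_N$ and the law of $\varphi^\circ+m$, both restricted to $\bbG\cap NF$.

\textup{(i)} If $F\subseteq A$, then $\tau_N(u)\le N^{-c}$ for every $u\in I$.

\textup{(ii)} In general, $\int_I\tau_N(u)\,du\le N^{-c}$.

\textup{(iii)} Suppose that $F$ contains a ball disjoint from $A$. Then, uniformly in $u\in I$, the total variation distance on $\bbG\cap NF$ between the law of $\psi$ given $\cD^u_N$ and the law of $\varphi+\sqrt{2u}(1-h_{A_N})$ tends to one.
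\end{theorem}

\noindent\emph{Outline of the proof.} The proof has four steps. In Step 1 we confine the conditioning to a thin shell, so that away from the shell the field is a free field plus an independent harmonic function $\Xi$. It then suffices to show that $\Xi$ has variance $o(N^{2-d})$. In Step 2 we compute this variance by exploring the interface from the other side. Inside the body this finishes the argument. Outside, the variance of $h_{\cC^u}(x)$ remains, and Step 3 bounds it by the variance of the capacity. In Step 4 we integrate over $u$.

\medskip
\noindent\textbf{Step 1. Reduction to a variance bound.}
Let $t=N^{3/4}$, $K^+=K_t\cap\bbZ^d$ and $S=\partial K^+$. Put
\[
\cD'=\{\cC^u\cap S=\emptyset\},\qquad\bbP'=\bbP[\,\cdot\,|\,\cD'].
\]
We have $\{\rho<t-1\}\subseteq\cD'\subseteq\cD^u_N$, and $\cC^u\subseteq K_t$ on $\cD'$. By Theorem~\ref{thm:interface}(ii), $\bbP'$ is within $N^{-1}$ of $\bbP[\,\cdot\,|\,\cD^u_N]$ in total variation. We write $\bbE'$ and $\Var'$ for expectation and variance under $\bbP'$.

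Let $V$ be the open set formed by the vertices of $(K\setminus\partial K)\cup(\bbZ^d\setminus K^+)$ and the open cables incident to them. The event $\cD'$ says that no path in $\{\psi\ne0\}$ joins $\partial K$ to $S$. It is determined by the field on $V^c$. By the Markov property, under $\bbP'$,
\begin{equation}\label{eq:decomp}
\psi=\varphi^V+\Xi\quad\text{on }V,
\end{equation}
where $\Xi$ is harmonic on $V$ and independent of $\varphi^V$. We define $m=\bbE'[\psi]=\bbE'[\Xi]$.

Fix a compact neighborhood $F'$ of $F$ that is disjoint from $\partial A$, and contained in $A$ if $F$ is. For large $N$ we have $\bbG\cap NF'\subseteq V$.

\begin{lemma}\label{lem:tv}
Let $\xi$ be a random function that is harmonic on $V$ and independent of $\varphi^V$. On $\bbG\cap NF$, the total variation distance between the laws of $\varphi^V+\xi$ and $\varphi^V+\bbE[\xi]$ is at most
\[
C\Big(N^{d-2}\max_{x\in\bbZ^d\cap NF'}\Var(\xi_x)\Big)^{1/2}.
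\]
\end{lemma}

\begin{proof}
We may assume that $\xi$ is centered. Take a cutoff $\zeta$ on $\bbZ^d$ with increments at most $C/N$. We require that it equal $1$ at the ends of the cables meeting $NF$, and that its support lie in $NF'$ together with its neighbors. Let $f$ be the linear interpolation of $\zeta\xi$. Then $f=\xi$ on $\bbG\cap NF$. Since $\xi$ is harmonic, summation by parts gives
\[
\cE(f)=\frac1{2d}\sum_{\{x,y\}}\xi_x\xi_y(\zeta_x-\zeta_y)^2 .
\]
Hence $\bbE[\cE(f)]\le CN^{d-2}\max_x\Var(\xi_x)$. Given $\xi$, the Cameron--Martin formula and Pinsker's inequality bound the distance between $\varphi^V+f$ and $\varphi^V$ by $\frac12\cE(f)^{1/2}$. Now average over $\xi$.
\end{proof}

\noindent\textbf{Step 2. Exploring from both sides.}
Let $x$ be a vertex of $NF'$ inside $NA$. Let $O$ be the open set formed by the vertices of $K^+\setminus S$ and the open cables incident to them. Explore the components of $\{\psi\neq0\}\cap\overline O$ that meet $S$, and let $O'\subseteq O$ be the open set that remains after removing their closures.

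The event $\cD'$ is $\{K\subseteq O'\}$, and $\psi$ vanishes on the boundary of $O'$. By the strong Markov property, under $\bbP'$ and given $O'$, the field $\psi$ on $O'$ has the law of $\varphi^{O'}$. Thus $m=0$ inside $NA$, and by \eqref{eq:decomp},
\[
\Var'(\Xi_x)=\bbE'[g_{O'}(x,x)]-g_V(x,x)\le g_O(x,x)-g_V(x,x)\le\max_{z\in\partial K}g_O(z,x).
\]
Each $z\in\partial K$ is within distance $t+2$ of a half-space that contains no vertex of $K^+$, and $|z-x|\ge cN$. Lemma~\ref{lem:escape}(ii) and \eqref{eq:green} give
\begin{equation}\label{eq:inside}
\Var'(\Xi_x)\le CN^{2-d}(t/N)^c .
\end{equation}

Now let $x$ be a vertex of $NF'$ outside $NA$. This time we explore $\cC^u$. Under $\bbP'$ and given $\cC^u$,
\begin{equation}\label{eq:outerlaw}
\psi\text{ has the law of }\sqrt{2u}\,(1-h_{\cC^u})+\varphi^{\bbG\setminus\cC^u}\text{ outside }\cC^u .
\end{equation}
By Lemma~\ref{lem:escape}(ii) again,
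\begin{equation}\label{eq:outergreen}
g_{K^c}(x,x)-g_V(x,x)\le\max_{z\in S}g_{K^c}(z,x)\le CN^{2-d}(t/N)^c .
\end{equation}
Since $K\subseteq\cC^u$, it follows from \eqref{eq:decomp} and \eqref{eq:outerlaw} that
\begin{equation}\label{eq:outside}
\Var'(\Xi_x)\le CN^{2-d}(t/N)^c+2u\Var'(h_{\cC^u}(x)).
\end{equation}

\noindent\textbf{Step 3. Comparison with the capacity.}
Let $K\subseteq G_1\subseteq G_2\subseteq K_t$ be compact, and let $x\in\bbG\cap NF'$ lie outside $NA$. We claim that
\begin{equation}\label{eq:compare}
c\big(\capa(G_2)-\capa(G_1)\big)\le N^{d-2}\big(h_{G_2}(x)-h_{G_1}(x)\big)\le C_2\big(\capa(G_2)-\capa(G_1)\big).
\end{equation}
By \eqref{eq:increment}, it is enough to show that $N^{d-2}g_{G_1^c}(y,x)$ is comparable to $1-h_{G_1}(y)$ for $y\in K_t$.

Let $\varepsilon$ be half the distance from $F'\setminus A$ to $A$, and let $T$ be the hitting time of $\{\dd=\varepsilon N\}$. For $z$ in this set, $N^{d-2}g_{G_1^c}(z,x)$ and $1-h_{G_1}(z)$ both lie between two positive constants. For the first this follows from \eqref{eq:green} and a Harnack chain around $K_t$, and for the second from Lemma~\ref{lem:escape}(i). By the strong Markov property at $T$, both functions of $y$ are comparable to $P_y[T<H_{G_1}]$. This proves \eqref{eq:compare}.

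\begin{lemma}\label{lem:association}
For $x$ as above, $\Var'(h_{\cC^u}(x))\le C_2^2N^{4-2d}\Var'(\capa(\cC^u))$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tilt}, the law of $\cC^u$ under $\bbP'$ is that of $\cC$ weighted by $e^{-u\,\capa(\cC)}1\{\cC\cap S=\emptyset\}$. We first prove the inequality for a discretization.

Divide each cable with both ends in $K^+$ into $2^k$ equal parts, and let $M_k\subseteq K_t$ be the set of division points, including the vertices. Add an extra point $\dagger$. Each loop defines a hyperedge, namely its trace on $M_k$. Each trajectory of an independent interlacement at level $u$ defines the hyperedge formed by its trace and $\dagger$. We discard hyperedges with fewer than two points. By the Poisson property, the hyperedges are present independently, each with probability less than one.

Let $\Gamma$ be the cluster of $K$ and $\Gamma'$ the cluster of $S\cup\{\dagger\}$, and condition them to be disjoint. Let $\cC_k$ be the cluster of $K$ formed by the loop hyperedges alone. Then $\Gamma$ has the law of $\cC_k$ weighted by $e^{-u\,\capa(\cC_k)}1\{\cC_k\cap S=\emptyset\}$.

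Increasing functions of $\Gamma$ are positively correlated under this conditioning. This is the inequality of \cite{BHK}, and we recall why it holds for hyperedges. Given $\Gamma'$, the set $\Gamma$ is the cluster of $K$ in the independent model from which the hyperedges meeting $\Gamma'$ are deleted. The same is true with the roles exchanged. So the operator
\[
R\Phi=\bbE\big[\,\bbE[\Phi(\Gamma)\,|\,\Gamma']\,\big|\,\Gamma\big]
\]
preserves increasing functions. Two applications of the Harris inequality give $\Cov(\Phi_1,\Phi_2)\ge\Cov(R\Phi_1,R\Phi_2)$ for increasing $\Phi_1,\Phi_2$. The Markov kernel $R$ jumps to $\Gamma=K$ with probability bounded below. Hence $R^j\Phi$ converges to a constant, and $\Cov(\Phi_1,\Phi_2)\ge0$.

Put $a=C_2N^{2-d}$. By \eqref{eq:compare}, both $h_\Gamma(x)$ and $a\,\capa(\Gamma)-h_\Gamma(x)$ are increasing in $\Gamma$. Therefore
\[
\Var(h_\Gamma(x))\le a\Cov(h_\Gamma(x),\capa(\Gamma)).
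\]
By the Cauchy--Schwarz inequality, $\Var(h_\Gamma(x))\le a^2\Var(\capa(\Gamma))$.

It remains to let $k\to\infty$. The range of a loop has finitely many boundary points, and their laws are diffuse. So almost surely any two loops that meet overlap in an interval. Consequently, if $\cC$ meets $S$, then so does $\cC_k$ for large $k$. Otherwise $\cC_k$ increases to a dense subset of $\cC$, and then $h_{\cC_k}(x)\to h_\cC(x)$ and $\capa(\cC_k)\to\capa(\cC)$. Bounded convergence gives the lemma.
\end{proof}

\noindent\textbf{Step 4. Conclusion.}
By the Markov property, $\varphi^\circ$ is the sum on $V$ of $\varphi^V$ and an independent centered harmonic function. This function vanishes inside the body, and outside its variance is bounded by \eqref{eq:outergreen}. We apply Lemma~\ref{lem:tv} to it and to $\Xi$. Using \eqref{eq:inside}, \eqref{eq:outside} and Lemma~\ref{lem:association}, we obtain
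\begin{equation}\label{eq:tau}
\tau_N(u)\le CN^{-c}+C\big(N^{2-d}\Var'(\capa(\cC^u))\big)^{1/2}.
\end{equation}
The last term is absent if $F\subseteq A$. This proves (i).

The set $S$ does not depend on $u$. By Lemma~\ref{lem:tilt},
\[
\frac{d}{du}\,\bbE'[\capa(\cC^u)]=-\Var'(\capa(\cC^u)).
\]
On $\cD'$ the capacity of $\cC^u$ lies between $\capa(K)$ and $\capa(K)+CtN^{d-3}$, by Proposition~\ref{prop:capacity}. Hence
\[
\int_IN^{2-d}\Var'(\capa(\cC^u))\,du\le Ct/N=CN^{-1/4}.
\]
Together with \eqref{eq:tau} and the Cauchy--Schwarz inequality, this proves (ii).

By \eqref{eq:compare} and Theorem~\ref{thm:interface}(i), outside an event of $\bbP'$-probability at most $4e^{-n}$,
\begin{equation}\label{eq:shift}
cw/N\le h_{\cC^u}(x)-h_K(x)\le Cw/N\quad\text{for all $x\in\bbG\cap NF$ outside $NA$}.
\end{equation}
Since $w/N\asymp N^{-(d-2)/d}$, taking expectations in \eqref{eq:outerlaw} gives \eqref{eq:mean}.

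For (iii), subtract $\sqrt{2u}(1-h_K)$ from the field and average over the vertices of the blow-up of the ball. Under the tilted law this average is centered Gaussian, with variance at most $CN^{2-d}$. Under $\bbP'$ and given $\cC^u$, it is Gaussian with variance at most $CN^{2-d}$, and on the event \eqref{eq:shift} its mean is at most $-cN^{-(d-2)/d}$. Since $N^{-(d-2)/d}\gg N^{-(d-2)/2}$, the claim follows. This completes the proof of Theorem~\ref{thm:field}. \hfill$\square$

\medskip

We end with the vacant set, in any dimension $d\ge3$. Let $A\subseteq(-M,M)^d$. Let $\widehat\cD^u_N$ be the event that the vacant set at level $u$ does not connect $A_N$ to the boundary of the box $[-MN,MN]^d$. By \cite[Theorem 0.1]{LS}, \cite[Theorem 4.1]{NS} and the equality of critical levels in \cite{DGRST},
\begin{equation}\label{eq:known}
\lim_NN^{2-d}\log\bbP[\widehat\cD^u_N]=-\tfrac1d(\sqrt{u_*}-\sqrt u)^2\Capa(A),\qquad0<u<u_* ,
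\end{equation}
where $u_*$ is the critical level of the vacant set. Let $\cN$ be the number of trajectories at level $u$ that meet the box. For tilted interlacements this number is Poisson, so its mean equals its variance. The conditioned process behaves differently.

\begin{prop}\label{prop:vacant}
For every compact interval $I\subseteq(0,u_*)$,
\[
\lim_N\int_I\frac{\bbE[\cN\,|\,\widehat\cD^u_N]-\Var(\cN\,|\,\widehat\cD^u_N)}{N^{d-2}}\,\frac{du}u=\frac{\Capa(A)}{2d}\int_I\sqrt{uu_*}\;\frac{du}u .
\]
\end{prop}

\begin{proof}
Let $\kappa_N$ be the capacity of the box. Given $\cN=k$, the probability of $\widehat\cD^u_N$ is a number $q_k$ that does not depend on $u$. With $u=e^s$, put
\[
\Lambda_N(s)=N^{2-d}\log\sum_k\frac{(u\kappa_N)^k}{k!}q_k=N^{2-d}\big(u\kappa_N+\log\bbP[\widehat\cD^u_N]\big).
\]
Then $N^{d-2}\Lambda_N'$ and $N^{d-2}\Lambda_N''$ are the conditional mean and variance of $\cN$. By \eqref{eq:known}, the convex functions $\Lambda_N$ converge to
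\[
\Lambda(s)=\tfrac1d\big(u\,\Capa([-M,M]^d)-(\sqrt{u_*}-\sqrt u)^2\Capa(A)\big).
\]
The limit is smooth, so $\Lambda_N'\to\Lambda'$ as well. The integral in the statement is the increment of $\Lambda_N-\Lambda_N'$ over $\log I$. It converges to the integral of $\Lambda'-\Lambda''=\frac1{2d}\sqrt{uu_*}\,\Capa(A)$.
\end{proof}

\begin{remark}
Several questions remain. We expect that Theorem~\ref{thm:field}(ii) holds for every $u$. We also expect that $\rho=N^{2/d+o(1)}$ for $d=4,5$, where Theorem~\ref{thm:interface}(ii) only gives the exponent $2/3$. If the vacant set is in the same universality class as the cable system, the exponents in Theorems~\ref{thm:cost} and~\ref{thm:interface} should apply to it for $3\le d\le5$. We have no proof of these statements.
\end{remark}

\appendix
\section{Capacity of discretized convex bodies}

The Brownian capacity $\Capa(G)$ is the infimum of $\frac12\int_{\bbR^d}|\nabla f|^2$ over functions that equal $1$ on $G$ and vanish at infinity.

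\begin{prop}\label{prop:capacity}
Let $0\le t\le N$, and let $G$ be compact with $K\subseteq G\subseteq K_t$. For $N\ge C$,
\[
\big|\capa(G)-\tfrac1d\Capa(A)N^{d-2}\big|\le C(t+1)N^{d-3}.
\]
\end{prop}

\begin{proof}
Let $A$ contain the ball with center $a$ and radius $r_0$, and put $A^\lambda=Na+\lambda(NA-Na)$. By convexity, $A^{1+s/(r_0N)}$ contains the $s$-neighborhood of $NA$. Likewise, $NA$ contains the $s$-neighborhood of $A^{1-s/(r_0N)}$ for $s<r_0N$. By scaling, $\Capa(A^\lambda)=(\lambda N)^{d-2}\Capa(A)$.

For the upper bound, let $f$ be a test function for $A^\lambda$ with $\lambda=1+(t+1+\sqrt d)/(r_0N)$. For $x\in\bbZ^d$ put $\bar f(x)=\int_{x+[0,1]^d}f$. The linear interpolation of $\bar f$ on $\bbG$ equals $1$ on $K_t$. By Jensen's inequality, for each coordinate vector $e_i$,
\[
\sum_x(\bar f(x+e_i)-\bar f(x))^2\le\int(\partial_if)^2 .
\]
Hence $\capa(G)\le\frac1d\Capa(A^\lambda)$.

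For the lower bound, let $\tilde f$ be the multilinear interpolation on $\bbR^d$ of the values of $h_K$ at the vertices. It equals $1$ on $A^{\lambda'}$, where $\lambda'=1-\sqrt d/(r_0N)$. By Jensen's inequality again,
\[
\int(\partial_i\tilde f)^2\le\sum_x(h_K(x+e_i)-h_K(x))^2 .
\]
Hence $\frac1d\Capa(A^{\lambda'})\le\capa(K)\le\capa(G)$. The proposition follows.
\end{proof}

\end{document}
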